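\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\cX}{\mathcal X}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}\newcommand{\cE}{\mathcal E}
\newcommand{\sC}{\mathsf C}\newcommand{\sD}{\mathsf D}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
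\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stability conditions at large volume]{Stability conditions at large volume\\ on projective manifolds and orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every projective orbifold, in any dimension and for any real polarization $\omega$, the central charge $-\int e^{-B-ia\omega}\ch$ belongs to a Bridgeland stability condition once $a$ is large. Todd, Gamma and twisted sector corrections are allowed. Skyscraper sheaves are stable, the support property holds on the full numerical lattice, and the moduli spaces of semistable objects are proper. Conversely, a proper algebraic orbifold with a numerical stability condition for which all simple sheaves are stable of one phase is projective. Finally we give a Moishezon threefold without any numerical stability condition.

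\medskip\noindent
{\sc R\'esum\'e.} Nous montrons que sur toute orbifold projective, en toute dimension et pour toute polarisation r\'eelle $\omega$, la charge centrale $-\int e^{-B-ia\omega}\ch$ provient d'une condition de stabilit\'e de Bridgeland d\`es que $a$ est assez grand. Les espaces de modules associ\'es sont propres. L'existence d'une condition de stabilit\'e g\'eom\'etrique caract\'erise les orbifolds projectives parmi les orbifolds alg\'ebriques propres. Enfin, nous donnons une vari\'et\'e de Moishezon sans condition de stabilit\'e num\'erique.
\end{abstract}

\maketitle

\section{Introduction}
Biswas and Schumacher \cite{bs} study stable bundles on K\"ahler orbifolds. For orbifolds of Hodge type they identify the Weil-Petersson form with the curvature of a determinant line bundle. For projective manifolds they extend both to a compactification of the moduli space, and they leave this step open for orbifolds. The underlying problem is to find a notion of stability whose moduli spaces are compact and whose determinant bundle stays positive at the boundary. Stability conditions in the sense of Bridgeland \cite{br} are suited to this, by the positivity lemma of Bayer and Macr\`i \cite{bm}. The Weil-Petersson class is the leading term, as $a\to\infty$, of the determinant class of the central charge
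\begin{equation}\label{eq:intro}
Z(E)=-\int e^{-B-ia\omega}\ch(E).
\end{equation}
That \eqref{eq:intro} comes from a stability condition at large volume is the prediction from string theory at the origin of the subject. For projective manifolds it is conjectured in \cite{bmt}.

Chunyi Li \cite{li} proved that every projective manifold carries a stability condition. His central charges are induced from projective space, so they involve a rational polarization and the Todd class of a normal bundle. Properness of the moduli spaces was shown in \cite{lll}. Prescribed charges such as \eqref{eq:intro} were obtained in \cite{oa} for threefolds with trivial canonical bundle. For orbifolds, existence was known in special cases, among them quotients by a finite group that fixes a stability condition \cite{po,mms}, Kleinian orbisurfaces \cite{lr}, and the twisted categories that occur on gerbes \cite{zli}. In \cite{lll} smooth proper Deligne-Mumford stacks are listed as an open case in which existence is expected.

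Our main result is that \eqref{eq:intro} is the central charge of a stability condition on {\em every orbifold of Hodge type, for every real polarization}, as soon as $a$ is large (Theorem~\ref{th:main}, Corollary~\ref{co:main}). The theorem allows any lower order correction and any positive weights at the orbifold points, and the moduli spaces are proper. To our knowledge the statement is new in this generality even for manifolds.

The Hodge condition cannot be dropped. It is equivalent to the existence of a geometric stability condition (Theorem~\ref{th:hodge}). Moreover there is a smooth proper algebraic space of dimension three with no numerical stability condition at all (Theorem~\ref{th:none}). So, for numerical stability conditions, the expectation of \cite{lll} holds when the coarse space is projective and fails in general.

We start from Li's stability conditions on $\PP^n$. Polishchuk's theorem \cite{po} transfers stability along an adjoint pair of functors under an exactness condition, which fails here by an error that tends to zero at large volume. Zhirui Li \cite{zli} also works with an adjoint pair and small errors in the phases. We claim no priority for that idea, and we prove the form we need in Section~\ref{se:tstr}. The main new ingredient is the estimate of Section~\ref{se:main}, which compares the transferred central charge with a prescribed one. Its constant does not depend on the polarization, and this is what gives access to real classes. We do not treat transcendental K\"ahler classes, and we do not compare the resulting notion with slope stability.

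\section{Algebraic orbifolds}\label{se:orbi}
By an {\em orbifold} we mean a connected, smooth, proper Deligne-Mumford stack $\cX$ over $\C$ of dimension $n\ge1$. The isotropy group of a general point may be non-trivial. Let $\pi:\cX\to X$ be the map to the coarse space. The functor $\pi_*$ is exact on quasi-coherent sheaves and preserves coherence, and a power of every line bundle descends to $X$. We omit $\pi^*$ for line bundles. We say that $\cX$ is of {\em Hodge type} if $X$ is projective. By Baily's theorem \cite{bai} this holds if $\cX$ carries a positive line bundle, which is the definition in \cite{bs}.

The category $D^b(\cX)$ is admissible in the derived category of a projective manifold \cite{bls}. Hence it is smooth and proper and has a Serre functor. Also the quotient $N(\cX)$ of its Grothendieck group by the radical of the Euler form $\chi$ is a lattice of finite rank. We extend $\chi$ bilinearly to $N(\cX)_\C$. The unbounded category $D_{qc}(\cX)$ is compactly generated, with the perfect complexes as compact objects, and the same holds with supports in a closed subset \cite{hr}.

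A {\em simple sheaf} $S$ is given by a point $x$ and an irreducible representation $\varrho$ of the isotropy group $G_x$. For a vector bundle $W$, the number $\chi(W,S)$ is the multiplicity of $\varrho$ in the fiber $W_x$. For any $\beta\in N(\cX)_\C$ we call the numbers $\chi(\beta,S)$ the {\em multiplicities} of $\beta$. A bundle $V$ is {\em generating} if all its multiplicities are positive. In this case $V\otimes\pi^*\pi_*(V^\vee\otimes F)\to F$ is surjective for every quasi-coherent $F$, see \cite{os}.

For the rest of this section $\cX$ is of Hodge type. Then generating bundles exist, and every coherent sheaf is a quotient of a bundle \cite{kr}. So $N(\cX)$ is spanned by finitely many bundles. As $0\le\chi(W,S)\le\rk W$, the simple sheaves have only finitely many classes in $N(\cX)$. The next lemma is an orbifold form of Serre's general position argument.

\begin{lemma}\label{le:serre}
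Let $L$ be ample on $X$, and let $W_1,W_2$ be bundles with $\chi(W_1,S)<\chi(W_2,S)$ for all simple $S$. For $t\gg0$ there is an exact sequence of bundles
$$0\to (W_1\otimes L^{-t})^{\oplus n}\to W_2^{\oplus n}\to W_3\to0 .$$
\end{lemma}
\begin{proof}
For $t\gg0$ the sheaf $\pi_*(W_1^\vee\otimes W_2)\otimes L^t$ is globally generated. The global homomorphisms then surject onto $\Hom_{G_x}(W_{1,x}^{\oplus n},W_{2,x}^{\oplus n})$ for all $x$. This is a sum of matrix spaces $\Hom(\C^{nm_1},\C^{nm_2})$ with $m_1<m_2$, so the non-injective maps have codimension at least $n+1$. A dimension count on an \'etale atlas shows that a general homomorphism is injective on all fibers.
\end{proof}

By the Riemann-Roch theorem, $\chi(\beta,E\otimes M)$ is a polynomial of degree at most $n$ in the numerical class of $M\in\Pic(X)$. Its value at $\xi\in N^1(X)_\C$ is denoted by $\chi(\beta,Ee^{\xi})$.

\begin{definition}
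A class $\gamma\in N(\cX)_\C$ is {\em admissible} if all its multiplicities are positive real numbers. For an ample $\omega\in N^1(X)_\R$ and $a>0$ we put
$$Z_{a\omega,\gamma}(E)=-\chi(\gamma,Ee^{-ia\omega}).$$
\end{definition}

Since $Z_{a\omega,\gamma}(S)=-\chi(\gamma,S)$, admissibility is necessary if the simple sheaves are to have phase $1$.

\begin{lemma}\label{le:approx}
For admissible $\gamma$ and $\kappa>0$ there are a generating bundle $V$ and $c>0$ with $|\chi(c\gamma,S)-\chi(V,S)|<\kappa\,\chi(V,S)$ for all simple $S$.
\end{lemma}
\begin{proof}
The real part of $\gamma$ has the same multiplicities as $\gamma$. Approximate it by a rational class $([W_2]-[W_1])/d$, and take $V=W_3$ from Lemma~\ref{le:serre} and $c=nd$.
\end{proof}

\begin{lemma}\label{le:cw}
Let $\Gamma\in H^*(\cX,\C)$ be a polynomial in Chern classes of bundles, with constant term $1$. There is an admissible $\gamma$ with $\chi(\gamma,Ee^\xi)=\int_\cX\Gamma e^{\xi}\ch(E)$ for all $E$ and $\xi$.
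\end{lemma}
\begin{proof}
The Riemann-Roch formula \cite{ka,to} is a sum of integrals over the components of the inertia stack. It involves a multiplicative Chern character, whose part of degree zero is the trace of the isotropy element. The term of the identity is $\int_\cX\ch\cdot\td$. On a generating bundle $V$, the trace of a non-trivial element differs from the rank. Hence a suitable polynomial $e$ in $[V]$ has Chern character $1$ on the identity component and $0$ on all others. The image of the ordinary Chern character with complex coefficients is a graded subalgebra, by the Adams operations. So $\Gamma\td^{-1}=\ch(\beta)$ for some $\beta$, and we take $\gamma=(e\beta)^\vee$. Its multiplicities are $\dim\varrho/|G_x|>0$.
\end{proof}

\section{Stability conditions and families of t-structures}\label{se:tstr}
\subsection{Stability conditions}
We use the notation of \cite{br}. A stability condition $\sigma=(Z,\cP)$ on a triangulated category $\sD$ consists of a slicing $\cP$ and a central charge $Z$ with $Z(E)\in\R_{>0}e^{i\pi\phi}$ for $0\ne E\in\cP(\phi)$. We always require the {\em support property}: $Z$ factors through a homomorphism $v$ to a lattice $\Lambda$ of finite rank, and $|v(E)|\le \mathrm{const}\cdot|Z(E)|$ for semistable $E$. The extreme phases of the Harder-Narasimhan factors $E_j$ of $E$ are $\phi^\pm_\sigma(E)$, and $\|E\|_\sigma=\sum|Z(E_j)|$ is the {\em mass}.

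We call $\sigma$ {\em rational} if $Z(\Lambda)\subset\Q[i]$. Then the heart $\cP(\theta,\theta+1]$ is noetherian whenever $e^{i\pi\theta}\in\R\cdot\Q[i]$, see \cite[Proposition 5.0.1]{ap}. On an orbifold, $\sigma$ is {\em numerical} if $Z$ factors through $N(\cX)$. It is {\em geometric} if, in addition, all simple sheaves are stable of the same phase. A {\em mass-Hom bound} means that for every $G$ there is a constant $c_G$ with $\dim\Hom(G,E)\le c_G\|E\|_\sigma$ for all $E$.

\begin{theorem}[{Halpern-Leistner, Robotis \cite[Theorem 2.35]{hlr}}]\label{th:hlr}
Let $\sigma$ be a numerical stability condition with a mass-Hom bound on a smooth and proper dg-category over $\C$. Then the semistable objects of fixed class and phase form an algebraic stack with a proper good moduli space.
\end{theorem}

\subsection{Projective space}
Let $h$ be the hyperplane class of $\PP^n$, and put $d_j(G)=h^j\ch_{n-j}(G)\in\frac1{n!}\Z$ and $a_m=m^2/2$.

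\begin{theorem}[cf.\ \cite{li,lll}]\label{th:li}
There is a constant $K\ge1$, depending only on $n$, such that for all large $m$ there is a geometric stability condition $\sigma_m=(Z_m,\cP_m)$ on $\PP^n$ with a mass-Hom bound and the following properties. Put $\delta_m=K/a_m$.
\begin{enumerate}
\item[(i)] $Z_m(G)=-\int e^{-ia_mh}\ch(G)$, and points have phase $1$.
\item[(ii)] $a_m^j|d_j(G)|\le K\|G\|_{\sigma_m}$ for all $G$ and $j$.
\item[(iii)] $\cP_m(\phi)\otimes\cO(\pm1)\subset\cP_m[\phi-\delta_m,\phi+\delta_m]$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\EE$ be an elliptic curve, and $H$ the product principal polarization of $\EE^n$. The following facts are in \cite[Sections 5 and 6]{li}. For rational $a>0$ and $b$ there is a unique stability condition $\sigma^{a,b}$ on $\EE^n$ with central charge $-\int e^{-(b+ia)H}\ch$ and points of phase $1$. It is taken with respect to a fixed lattice through which all $H^j\ch_{n-j}$ factor. Tensoring with a line bundle of class $H$ takes $\sigma^{a,b}$ to $\sigma^{a,b+1}$. If $[m]$ is multiplication by $m$, then $F\in\cP^{m^2a,m^2b}(\phi)$ if and only if $[m]_*F\in\cP^{a,b}(\phi)$. Finally, let $g:\EE^n\to\PP^n$ be the quotient by $(\Z/2)^n\rtimes S_n$. Then the condition $g^*G\in\cP^{a,b}(\phi)$ defines a stability condition on $\PP^n$. By \cite{lll} it is geometric and has a mass-Hom bound.

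Take $(a,b)=(m^2,0)$ and divide the central charge by $\deg g$. Since $g^*h=2H$, we get (i). We have $H^j\ch_{n-j}([m]_*g^*G)=\deg g\cdot a_m^jd_j(G)$, so (ii) follows from the support property of $\sigma^{1,0}$. That property, the deformation theorem \cite[Theorem 7.1]{br} and uniqueness show that the distance from $\cP^{1,0}$ to $\cP^{1,b}$ is $O(|b|)$. For $G\in\cP_m(\phi)$ the object $[m]_*g^*(G(\pm1))$ lies in $\cP^{1,\pm1/a_m}(\phi)$. As $[m]_*g^*$ preserves Harder-Narasimhan filtrations, (iii) follows.
\end{proof}

We write $\|G\|$ for $\|G\|_{\sigma_m}$. Expanding in the $d_j(G)$ and using (ii), we find a constant $K_1$, depending only on $n$, such that
\begin{align}
|Z_m(G(t))|&\le K_1\|G\| &&\text{for } |t|\le a_m,\label{eq:twist}\\
-\chi(G(t)e^{-ia_mh})&=Z_m(G)+o(1)\|G\| &&\text{for fixed $t$ and } m\to\infty,\label{eq:todd}
\end{align}
uniformly in $G$.

\subsection{Transfer of t-structures}
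A {\em scale} on $\sD$ is a family of bounded t-structures $(\sD^{>\phi},\sD^{\le\phi})$, $\phi\in\R$, such that $\sD^{>\phi}$ decreases with $\phi$ and $\sD^{>\phi+1}=\sD^{>\phi}[1]$. Here $\sD^{\le\phi}$ is the right orthogonal of $\sD^{>\phi}$. We put $\sD(\alpha,\beta]=\sD^{>\alpha}\cap\sD^{\le\beta}$.

Let $\wh\sC$ be a compactly generated triangulated category, $\sC$ its subcategory of compact objects, and $(Z,\cP)$ a rational stability condition on $\sC$. Let $\wh\sD$ be triangulated with coproducts. Let $U:\wh\sD\to\wh\sC$ be an exact functor that preserves coproducts, annihilates no non-zero object, and has a left adjoint $J$. Put $\sD=U^{-1}(\sC)$. The case $\epsilon=0$ of the next statement is due to Polishchuk \cite{po}.

\begin{proposition}\label{pr:transfer}
Assume that $UJ\,\cP(\phi)\subset\cP(\ge\phi-\epsilon)$ for all $\phi$, where $0\le\epsilon\le1/2$. Let $\wh\sD^{>\phi}$ be the closure of $J\cP(>\phi)$ under coproducts and extensions. Then $\sD^{>\phi}=\sD\cap\wh\sD^{>\phi}$ defines a scale on $\sD$, and
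\begin{equation}\label{eq:sandwich}
\sD^{\le\phi}=U^{-1}\cP(\le\phi),\qquad U^{-1}\cP(>\phi)\subset\sD^{>\phi}\subset U^{-1}\cP(>\phi-\epsilon).
\end{equation}
\end{proposition}
\begin{proof}
A set of compact objects generates a t-structure \cite[Theorem A.1]{ajs}. So $\cP(>\phi)$ generates a t-structure $(\wh\sC^{>\phi},\wh\sC^{\le\phi})$, which extends the given one on $\sC$. Since $J$ preserves compactness, $\wh\sD^{>\phi}$ also defines a t-structure. Its right orthogonal is $U^{-1}\wh\sC^{\le\phi}$, and $U\wh\sD^{>\phi}\subset\wh\sC^{>\phi-\epsilon}$. Let $A\to E\to B$ be the truncation triangle of $E\in\sD$. We must show that $UA\in\sC$.

Choose $\theta\in\frac12\Z\cap[\phi-1,\phi-\epsilon]$. Let $\cA=\cP(\theta,\theta+1]$, and let $\wh\cA$ be the corresponding heart in $\wh\sC$. We claim that a subobject $M$ in $\wh\cA$ of an object $G\in\cA$ lies in $\cA$. As $\cA$ is noetherian, there is a maximal $M_0\subset M$ with $M_0\in\cA$. If $M/M_0\neq0$, some object of $\cP(>\theta)$ maps non-trivially to it, and hence so does some object of $\cA$. The image in $G/M_0$ lies in $\cA$ and is contained in $M/M_0$. This contradicts maximality.

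With respect to $\wh\cA$, the object $UA$ lies in degrees $\le0$ and $UB$ in degrees $\ge0$. So $\tau^{\le-1}UA=\tau^{\le-1}UE$, and $H^0(UA)$ is a subobject of $H^0(UE)$. By the claim $UA\in\sC$.

If $UE\in\cP(>\phi)$, then $UB$ is an extension of $UA[1]$ by $UE$ and lies in $\cP(>\phi)\cap\cP(\le\phi)=0$. So $B=0$. This completes the proof of \eqref{eq:sandwich}, which implies boundedness.
\end{proof}

\subsection{From scales to stability conditions}
The following is a variant of Bridgeland's deformation theorem in which no initial stability condition is given. Put $\eta=1/20$.

\begin{proposition}\label{pr:rect}
Let $\sD$ carry a scale, and let $v:K(\sD)\to\Lambda$ and $Z:\Lambda\to\C$ be homomorphisms, with $\Lambda$ a lattice of finite rank. Assume that there are $s,c>0$ such that, for all $\phi$ and all $0\ne E\in\sD(\phi-s,\phi]$,
$$Z(E)\in\R_{>0}\,e^{i\pi(\phi-\eta,\phi+\eta)},\qquad |v(E)|\le c|Z(E)|.$$
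Then there is a stability condition $(Z,\cQ)$ with $\cQ(\psi)\subset\sD(\psi-3\eta,\psi+3\eta]$.
\end{proposition}
\begin{proof}
By repeated truncation we get, with a larger $c$,
\begin{equation}\label{eq:wide}
Z(E)\in\R_{>0}\,e^{i\pi(\alpha-\eta,\beta+\eta)},\quad |v(E)|\le c|Z(E)|
\end{equation}
for $0\ne E\in\sD(\alpha,\beta]$ with $\beta-\alpha\le2/3$.

{\em The heart.} We work in the abelian category $\sD(-\frac12,\frac12]$, in which truncation at any $\theta\in[-\frac12,\frac12]$ defines a torsion pair. Let $\cN=\sD(-\eta,\eta]$. For $E\in\cN$, call a subobject $A$ and the quotient $E/A$ {\em strict} if both lie in $\cN$. Let $\cT\subset\cN$ consist of the objects all of whose non-zero strict quotients have $\im Z>0$. Let $\cF\subset\cN$ consist of those all of whose strict subobjects have $\im Z\le0$.

On non-zero objects of $\cN$ the function $\re Z$ is positive and dominates a multiple of $|v|$. So the strict subobjects of $E\in\cN$ have finitely many classes. Choose one, say $A$, with maximal $\im Z$, and subject to this with minimal $\re Z$. Then $A\in\cT$ and $E/A\in\cF$.

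Suppose that a morphism $A\to B$ with $A\in\cT$, $B\in\cF$ has image $I\neq0$. Then $I\in\cN$. Truncate the kernel at $-\eta$. This gives a subobject $R'\in\cN$ with quotient $R''\in\sD(-\frac12,-\eta]$. The quotient $A/R'$ is an extension of $I$ by $R''$, hence it is strict. Since $\im Z(R'')\le0$, we obtain $\im Z(I)>0$. Dually, let $Q'\in\sD(\eta,\frac12]$ be the truncation of the cokernel. Its preimage in $B$ is strict and $\im Z(Q')\ge0$, so $\im Z(I)\le0$. This contradiction shows that $\Hom(\cT,\cF)=0$.

Consequently the extension closures $\langle\sD^{>\eta},\cT\rangle$ and $\langle\cF,\sD^{\le-\eta}\rangle$ form a bounded t-structure. Let $\cH\subset\sD(-\eta,1+\eta]$ be its heart. Truncation at any $\theta\in[\eta,1-\eta]$ defines a torsion pair in $\cH$. Every object of $\cH$ is filtered by objects of $\cF[1]$, $\sD(\frac12,1-\eta]$, $\sD(\eta,\frac12]$ and $\cT$. So $Z$ is a stability function on $\cH$. Cutting at $\frac12$ and using \eqref{eq:wide}, we also see that the phases satisfy
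\begin{equation}\label{eq:phases}
\psi>\theta-\eta \text{ on }\cH\cap\sD^{>\theta},\qquad \psi<\theta+\eta\text{ on }\cH\cap\sD^{\le\theta}.
\end{equation}

{\em Harder-Narasimhan filtrations.} Fix $E\in\cH$ and $t\in\R$. We claim that the subobjects $B\subset E$ with $\re Z(B)\le t$ have finitely many classes. Let $B'\subset E'$ be the torsion parts for $\theta=\frac12$. On the torsion class, which contains $B'$ and $E'/B'$, the function $\im Z-\re Z$ dominates a multiple of $|v|$. So $v(B')$ is bounded. On the torsion-free class the same holds for $\im Z+\re Z$, and this function is bounded above on the objects $B/B'$. The claim follows. It excludes infinite chains of subobjects with increasing phases and of quotients with decreasing phases. By \cite[Propositions 2.4 and 5.3]{br} we obtain a slicing $\cQ$.

{\em Position of the slices.} Let $E\in\cH$ be semistable of phase $\psi$. If $\psi\le1-2\eta$, then \eqref{eq:phases} with $\theta=\psi+\eta$ gives $E\in\sD^{\le\psi+\eta}$. Otherwise $E\in\sD^{\le1+\eta}\subset\sD^{\le\psi+3\eta}$. In the same way $E\in\sD^{>\psi-3\eta}$. Now \eqref{eq:wide} gives the support property.
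\end{proof}

\section{Stability conditions at large volume}\label{se:main}

\begin{theorem}\label{th:main}
Let $\cX$ be an orbifold of Hodge type, $\omega\in N^1(X)_\R$ ample, and $\gamma\in N(\cX)_\C$ admissible. There is a number $a_0$, which can be chosen locally uniformly in $(\omega,\gamma)$, such that for every $a\ge a_0$ there is a geometric stability condition on $D^b(\cX)$ with central charge $Z_{a\omega,\gamma}$. It has the support property with respect to $N(\cX)$ and a mass-Hom bound. The semistable objects of any fixed class and phase have a proper good moduli space.
\end{theorem}

Lemma~\ref{le:cw} gives the following special case.

\begin{corollary}\label{co:main}
Let $B\in N^1(X)_\R$, and let $\Gamma$ be $1$, $\sqrt{\td}$, the Gamma class, or any other polynomial in Chern classes with constant term $1$. The conclusions of Theorem~\ref{th:main} hold for
$$Z(E)=-\int_\cX e^{-B-ia\omega}\,\Gamma\ch(E).$$
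\end{corollary}

The proof has three steps. A finite map to $\PP^n$ gives a scale on $D^b(\cX)$ for each large $m$. On its thin slices we compare $Z_{a\omega,\gamma}$ with the mass on $\PP^n$, first varying $\gamma$ and then $\omega$. Finally we apply Proposition~\ref{pr:rect}.

\subsection{Construction of initial t-structures}\label{se:initial}
Put $\kappa=1/100$. We may multiply $\gamma$ by a positive constant. So by Lemma~\ref{le:approx} there is a generating bundle $V$ with
\begin{equation}\label{eq:V}
|\chi(\gamma,S)-\chi(V,S)|<\kappa\,\chi(V,S)\quad\text{for all simple } S.
\end{equation}
Let $\rho$ be the Picard number of $X$, and choose a basis $e_1,\dots,e_\rho$ of $N^1(X)_\Q$ such that all $\omega\pm e_j$ are ample. Let $0<\kappa'\le1/2$. This number will be fixed in Section~\ref{se:end}, in terms of $n$, $\rho$ and $\gamma$ only. Choose a rational class $h$ such that all $h\pm e_j$ are ample and the coordinates of $\omega-h$ have absolute value less than $\kappa'$.

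We multiply $\omega$, $h$ and the $e_j$ by one large, divisible integer, which only rescales $a$. Then $h=c_1(L)$ and $e_j=c_1(M_j)$, with $L$ and $L\otimes M_j^{\pm1}$ very ample. General sections of $L$ define a finite map $X\to\PP^n$. Let $q:\cX\to\PP^n$ be its composition with $\pi$. For a bundle $W$ put
$$U_W(E)=q_*(W^\vee\otimes E),\qquad U=U_V,\qquad J(G)=V\otimes q^*G,$$
all functors being derived. The functor $U$ is exact and faithful on quasi-coherent sheaves, and it detects coherence because $V$ is generating. Hence $U^{-1}D^b(\PP^n)=D^b(\cX)=:\sD$.

An $r$-regular sheaf $\mathcal B$ on $\PP^n$, with $r\ge0$, has a finite resolution whose $j$-th term is a sum of copies of $\cO(-r-j)$. If $\delta_m\le1$, Theorem~\ref{th:li}(iii) therefore gives
\begin{equation}\label{eq:reg}
\mathcal B\otimes\cP_m(\phi)\subset\cP_m(\ge\phi-r\delta_m).
\end{equation}
The functor $UJ$ is the tensor product with $q_*(V^\vee\otimes V)$. So for large $m$ Proposition~\ref{pr:transfer} applies, with $\epsilon=\epsilon_m\to0$. We get a scale on $\sD$, which depends on $m$.

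\begin{lemma}\label{le:shift}
For every bundle $W$ there is a number $r_W$ with the following property. If $M\in\Pic(X)$, if $r\ge0$ is an integer, and if $L^r\otimes M^{\pm1}$ are nef, then
$$U_W(\sD(\alpha,\beta]\otimes M)\subset\cP_m(\alpha-\theta,\beta+\theta],\qquad\theta=(r+r_W)\delta_m .$$
\end{lemma}
\begin{proof}
By Fujita's vanishing theorem \cite[1.4.35]{laz} there is an $r_W$ such that
$$\mathcal B'=q_*(W^\vee\otimes M\otimes V),\qquad \mathcal B''=q_*(V^\vee\otimes W\otimes M^{-1})$$
are $(r+r_W)$-regular for all such $M$ and $r$. We have $U_W(JG\otimes M)=\mathcal B'\otimes G$. By \eqref{eq:reg}, the functor $U_W(-\otimes M)$ maps the generators of $\wh\sD^{>\alpha}$ into $\wh\sC^{>\alpha-\theta}$. This gives the lower bound.

Let $G\in\cP_m(>\beta+\theta)$ and $G'=W\otimes M^{-1}\otimes q^*G$. Then $UG'=\mathcal B''\otimes G$ lies in $\cP_m(>\beta)$, so $G'\in\sD^{>\beta}$ by \eqref{eq:sandwich}. For $E\in\sD^{\le\beta}$ we get $\Hom(G,U_W(E\otimes M))=\Hom(G',E)=0$, which is the upper bound.
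\end{proof}

\subsection{Estimates for the central charge}
Call $E$ {\em thin} if $0\ne E\in\sD(\phi-\delta_m,\phi]$ for some $\phi$, which we regard as part of the data. For thin $E$, $\beta\in N(\cX)_\C$ and $x\in\C^\rho$ put
$$F_E(\beta;x)=-\frac{e^{-i\pi\phi}}{\|UE\|}\;\chi\bigl(\beta,\,Ee^{a_m(-ih+\sum x_je_j)}\bigr).$$
This is linear in $\beta$ and a polynomial of degree at most $n$ in $x$. Below, $o(1)$ refers to $m\to\infty$ and is uniform over all thin objects.

For a fixed bundle $W$, all phases of $U_WE$ are $\phi+o(1)$ by Lemma~\ref{le:shift}. With \eqref{eq:todd} we obtain, for any fixed integer $t$,
\begin{equation}\label{eq:star}
F_E(W\otimes L^t;0)=(1+o(1))\,\|U_WE\|/\|UE\| .
\end{equation}

\begin{proposition}\label{pr:gamma}
For every bundle $W$ we have $\|U_WE\|\le(\rk W+1+o(1))\|UE\|$. Moreover $|F_E(\gamma;0)-1|\le\kappa+o(1)$.
\end{proposition}
\begin{proof}
Apply \eqref{eq:star} to the three terms of the sequence in Lemma~\ref{le:serre}, and take real parts. We find that
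\begin{equation}\label{eq:mono}
\|U_{W_1}E\|\le(1+o(1))\|U_{W_2}E\|
\end{equation}
whenever all multiplicities of $[W_2]-[W_1]$ are positive. The first assertion is the case $W_1=W$, $W_2=V^{\oplus(\rk W+1)}$.

So the linear forms $F_E(\,\cdot\,;0)$ on $N(\cX)_\C$ are bounded for large $m$. Let $\lambda$ be the limit of a sequence of them with $m\to\infty$. It is real on $N(\cX)$, and $\lambda(V)=1$. By \eqref{eq:mono} it is non-negative on integral classes with positive multiplicities. By homogeneity and continuity it is non-negative on all real classes with non-negative multiplicities. This applies to $\pm\im\gamma$, and by \eqref{eq:V} to $\kappa[V]\pm(\re\gamma-[V])$. Hence $|\lambda(\gamma)-1|\le\kappa$.
\end{proof}

The next estimate uses twists of size comparable to $a_m$. It is essential that its constant does not depend on $L$.

\begin{proposition}\label{pr:omega}
There is a constant $K_2$, depending only on $n$ and $\rho$, with the following property. For every bundle $W$, all large $m$ and all thin $E$, the coefficients of the polynomial $F_E(W;x)$ are at most $K_2\|U_WE\|/\|UE\|$ in absolute value.
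\end{proposition}
\begin{proof}
Let $r=\lfloor a_m/(8(2n+1)K)\rfloor$, and let $M=\bigotimes M_j^{k_j}$ with $\sum|k_j|\le r$. The bundle $M\otimes L^r$ is globally generated, hence generated by $n+1$ sections. Their Koszul complex gives an exact sequence
$$0\to N_n\to\dots\to N_1\to(L^{-r})^{\oplus(n+1)}\to M\to0,$$
where $N_j$ is a sum of copies of $M^{-j}\otimes L^{-(j+1)r}$. For each line bundle $N$ that occurs, $L^{(2n+1)r}\otimes N^{\pm1}$ are nef. Since $(2n+1)r\delta_m\le1/8$, Lemma~\ref{le:shift} shows that $U_W(E\otimes N)$ lies in $\cP_m(\phi-\frac14,\phi+\frac14)$ for large $m$.

Let $R$ be the kernel of the map onto $M$. Then $U_W(E\otimes R)$ lies in the same interval. Indeed, the resolution of $R$ by the $N_j$ gives the lower bound for its phases, and the sequence defining $R$ gives the upper bound.

For $G\in\cP_m(\phi-\frac14,\phi+\frac14)$ we have $\|G\|\le2\re(e^{-i\pi\phi}Z_m(G))$, and the right hand side is additive. Together with \eqref{eq:twist} this yields
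$$\|U_W(E\otimes M)\|\le2(n+1)\,|Z_m((U_WE)(-r))|\le2(n+1)K_1\|U_WE\| .$$
By \eqref{eq:todd} we conclude that, for large $m$,
$$|F_E(W;k/a_m)|\le4(n+1)K_1\,\|U_WE\|/\|UE\| .$$
The points $k/a_m$ include a grid $\{0,u,\dots,nu\}^\rho$, with $u=\lfloor r/(n\rho)\rfloor/a_m$. As $m\to\infty$, the mesh $u$ tends to $1/(8(2n+1)n\rho K)$. Lagrange interpolation now bounds the coefficients.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{se:end}
Fix bundles $W_l$ that span $N(\cX)$ and write $\gamma=\sum c_l[W_l]$. By Propositions~\ref{pr:gamma} and~\ref{pr:omega}, for large $m$ the coefficients of $F_E(\gamma;x)$ are at most
$$K_3=K_2\sum_l(|c_l|+1)(\rk W_l+2).$$
This number does not depend on the choice of $h$. We may therefore assume that $\kappa'$ was chosen in Section~\ref{se:initial} with $2\kappa'\binom{n+\rho}{n}K_3\le\kappa$. Then for large $m$ and thin $E$,
$$|F_E(\gamma;x)-1|\le3\kappa\qquad\text{if all }|x_j|\le2\kappa'.$$
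Given a large $a$, choose $m$ with $a_m\le a<a_{m+1}$. Since $a_{m+1}/a_m\to1$, the coordinates of $-i(a\omega/a_m-h)$ are at most $2\kappa'$ in absolute value. So $Z=Z_{a\omega,\gamma}$ satisfies
\begin{equation}\label{eq:key}
\bigl|Z(E)-e^{i\pi\phi}\|UE\|\bigr|\le3\kappa\|UE\|\qquad\text{for all thin } E .
\end{equation}
The choices of $V$, $L$ and $M_j$, and the lower bound on $m$, remain valid for all nearby $\omega$ and all nearby admissible $\gamma$.

{\em Existence.} As $3\kappa<\sin(\pi\eta)$, the phase condition of Proposition~\ref{pr:rect} holds with $s=\delta_m$. For thin $E$, Theorem~\ref{th:li}(ii), Proposition~\ref{pr:gamma} and \eqref{eq:key} give
$$|\chi(W_l,E)|\le\mathrm{const}\cdot\|U_{W_l}E\|\le\mathrm{const}\cdot\|UE\|\le\mathrm{const}\cdot|Z(E)| .$$
This is the second condition, with $\Lambda=N(\cX)$. We obtain a stability condition $\tau=(Z,\cQ)$. Assume $\epsilon_m\le1/60$. Then
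\begin{equation}\label{eq:close}
|\phi^\pm_\tau(E)-\phi^\pm_{\sigma_m}(UE)|\le3\eta+\epsilon_m\le1/6\qquad\text{for all }E\ne0 .
\end{equation}
Indeed, $U\cQ(\psi)\subset\cP_m(\psi-3\eta-\epsilon_m,\psi+3\eta]$ gives two of the four inequalities. For the other two, note that $E\in\sD(\alpha,\beta]$ for $\alpha<\phi^-_{\sigma_m}(UE)$ and $\beta=\phi^+_{\sigma_m}(UE)$, by \eqref{eq:sandwich}. Now use that the first Harder-Narasimhan factor maps non-trivially to $E$, and $E$ to the last one.

{\em Simple sheaves.} For simple $S$ we have $US=\cO_p^{\oplus k}$ with $1\le k\le\rk V$. Suppose that $S$ is not stable. By \eqref{eq:close} there is a triangle $A\to S\to B$ with non-zero $A,B\in\cQ[\frac56,\frac76]$, and then $UA,UB\in\cP_m[\frac23,\frac43]$. Taking real parts of central charges gives $\|UA\|+\|UB\|\le2\rk V$. Assume $a_m>2Kn!\rk V$. By Theorem~\ref{th:li}(ii), every Harder-Narasimhan factor of $UA$ or $UB$ has $d_j=0$ for $j\ge1$. Its central charge is real, so its phase is $1$. As $\cO_p$ is simple in $\cP_m(1)$, both $UA$ and $UB$ are sums of copies of $\cO_p$. Hence $A$ and $B$ are sheaves, which contradicts the simplicity of $S$. So $S$ is stable. Its phase is $1$, by \eqref{eq:close} and because $Z(S)<0$.

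{\em Moduli spaces.} For $\tau$-semistable $E$, the support property and \eqref{eq:close} give $\|UE\|\le2|Z_m(UE)|\le\mathrm{const}\cdot|Z(E)|$. Therefore
$$\dim\Hom(JG,E)=\dim\Hom(G,UE)\le c_G\|E\|_\tau$$
with some constant $c_G$. By subadditivity this holds for all $E$. The objects $JG$, $G\in D^b(\PP^n)$, are compact generators of $D_{qc}(\cX)$, so they generate $D^b(\cX)$ under cones and summands. The bound is preserved by both operations. Thus $\tau$ has a mass-Hom bound, and Theorem~\ref{th:hlr} completes the proof. \qed

\section{Positive line bundles and the Hodge condition}
In this section $\cX$ is any orbifold, and $\sigma=(Z,\cP)$ is numerical.

\subsection{The determinant line bundle}
Let $T$ be a smooth projective curve, and let $\cE\in D^b(\cX\times T)$ be a family with $Z(\cE_t)\neq0$. Let $p_1,p_2$ be the projections. Rescale $\sigma$ so that $Z(\cE_t)=-1$, and write $\im Z=\chi(w,-)$ with $w\in K(\cX)_\R$. Following \cite{bm} we put
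$$\lambda_\sigma=\det p_{2*}(w^\vee\otimes\cE)\in\Pic(T)_\R .$$
The direct image has rank zero, so $\deg\lambda_\sigma=\im Z(p_{1*}\cE)$.

\begin{remark}
Let $\cE$ be a family of bundles of rank $r$ with fixed determinant, and let $Z$ be given by \eqref{eq:intro}. The expansion $\ch(\cE)=e^{c_1(\cE)/r}(r+\ch_2(\mathrm{End}\,\cE)/2r+\dots)$ gives
$$\deg\lambda_\sigma=-\frac{n}{2r^2a\int_\cX\omega^n}\int_{\cX\times T}\ch_2(\mathrm{End}\,\cE)\,\omega^{n-1}+O(a^{-2}).$$
For slope stable bundles the leading term is a positive multiple of the Weil-Petersson area of $T$, by \cite[Proposition 4.3]{bs}.
\end{remark}

\begin{proposition}[cf.\ \cite{bm}]\label{pr:pos}
If all $\cE_t$ lie in $\cP(1)$, then $\deg\lambda_\sigma\ge0$. If moreover no stable object is a Jordan-H\"older factor of infinitely many $\cE_t$, then $\deg\lambda_\sigma>0$.
\end{proposition}
\begin{proof}
After twisting with a line bundle on $T$ we may assume $G=p_{1*}\cE\ne0$. It suffices to show that $G\in\cP[0,1]$, and that $G\in\cP(0,1)$ in the second case. For $A\in D^b(\cX)$ let $R_A=p_{2*}(A^\vee\otimes\cE)$. Its fibers are $\mathrm{RHom}(A,\cE_t)$, and $\Hom(A,G)=H^0(T,R_A)$.

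Let $A$ be stable. If its phase is $>1$, then $R_A$ lies in degrees $\ge1$. If its phase is $1$, then in the second case all fibers lie in degrees $\ge0$, and the general fiber in degrees $\ge1$. The cohomology sheaf in degree zero is then both torsion and torsion-free. In either case $\Hom(A,G)=0$.

Let $A'$ be the image of $A$ under the inverse Serre functor. Then $\Hom(G,A)$ is dual to $H^0(T,R_{A'})$, and the $j$-th cohomology of the fiber of $R_{A'}$ is dual to $\Hom(\cE_t,A[-j])$. If $A$ has phase $<0$, then $R_{A'}$ lies in degrees $\le-2$. If $A$ has phase $0$, then in the second case $R_{A'}$ lies in degrees $\le-1$, with torsion cohomology in degree $-1$. In either case $\Hom(G,A)=0$.
\end{proof}

\subsection{Characterization of orbifolds of Hodge type}
Villalobos-Paz \cite{vp} proved that a non-projective Moishezon space with $\Q$-factorial, log terminal singularities contains a rational curve $C$ with $-[C]\in\overline{NE}$. As observed there, this combines well with the positivity lemma.

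\begin{theorem}\label{th:hodge}
An orbifold carries a geometric stability condition if and only if it is of Hodge type.
\end{theorem}
\begin{proof}
One direction is Theorem~\ref{th:main}. Let $\sigma$ be geometric, rotated so that the simple sheaves have phase $1$, and write $\im Z=\chi(w,-)$. The class $\det w^\vee$ descends to $\ell\in\Pic(X)_\R$. Every irreducible curve in $X$ is the image of a map $f:T\to\cX$ from a smooth projective curve. Let $\cE=(f,\mathrm{id})_*\cO_T$. Its fiber at $t$ is a non-zero sheaf of finite length supported at $f(t)$. Proposition~\ref{pr:pos} gives $\deg f^*\det w^\vee>0$. So $\ell$ is positive on all curves, and no curve has $-[C]\in\overline{NE}(X)$. Quotient singularities are $\Q$-factorial and log terminal. Hence $X$ is projective.
\end{proof}

\section{A Moishezon manifold without stability conditions}

\begin{theorem}\label{th:none}
There is a smooth, proper algebraic space $X$ of dimension three over $\C$ such that $D^b(X)$ has no numerical stability condition.
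\end{theorem}

The space $X$ will contain a homologically trivial rational curve $C$. We first show that a stability condition would restrict to the complexes supported on $C$. We then transfer it to a surface through $C$, where it cannot exist. Our example is not a scheme, and the case of complete non-projective varieties remains open.

\subsection{Construction}
Let $A=\EE^4$, and let $\wt A$ be the blow-up at the origin, with exceptional divisor $P\simeq\PP^3$. For a sufficiently ample divisor $\Theta$ on $A$, the class $\Theta-2P$ is very ample. A general member $\wt Y$ is smooth and meets $P$ in a smooth quadric. Its image $Y\subset A$ has an ordinary double point at the origin and is smooth elsewhere. Contracting one ruling of the quadric gives a small resolution $X\to Y$, which is an algebraic space \cite{ar}. Let $C\simeq\PP^1$ be the exceptional curve.

By the Lefschetz theorem $H_2(\wt Y)=H_2(\wt A)$. So the two rulings are homologous in $\wt Y$, and $[C]=0$ in $H_2(X)$. For every perfect complex $G$ we get $\chi(G,\cO_C(-1))=-\deg(G|_C)=0$.

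Assume that $\sigma=(Z,\cP)$ is a numerical stability condition on $X$. Then
\begin{equation}\label{eq:zero}
Z(\cO_C(-1))=0 .
\end{equation}
This is a rational linear condition on $Z$. After a small deformation we may assume that $\sigma$ is rational and still satisfies \eqref{eq:zero}.

\subsection{Restriction to the exceptional curve}
The next lemma is a case of the open heart property of Abramovich and Polishchuk \cite{ap}. We include a proof because $X$ is not projective.

\begin{lemma}\label{le:open}
Let $T$ be a smooth connected curve, and $\cE$ a perfect complex on $X\times T$. If one fiber $\cE_{t_0}$ lies in $\cP(\phi)$, then all but countably many do.
\end{lemma}
\begin{proof}
Let $\theta\geq\phi$ be such that $\cA=\cP(\theta-1,\theta]$ is noetherian. We show that $\cE_t\in\cP(\le\theta)$ for all but finitely many $t$. This suffices, since such $\theta$ are dense and the same argument applies to the dual family and the dual stability condition.

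We may assume that $T=\mathrm{Spec}\,R$ and that $z\in R$ generates the ideal of $t_0$. The t-structure extends to $D_{qc}(X)$, compatibly with filtered colimits and with heart $\mathrm{Ind}\,\cA$ \cite[Proposition 2.13]{agh}. The ring $R$ acts on the cohomology objects $H^j$ of $p_{1*}\cE$. For $G\in\cA$ the $R$-object $G\otimes_\C R$ is noetherian, by the Hilbert basis theorem \cite[B5]{az}. The objects $p_1^*G$ generate the perfect complexes under shifts, cones and summands. So $p_{1*}\cE$ is bounded, and each $H^j$ is noetherian and a quotient of some $G\otimes R$.

Let $H^k$ be the lowest non-zero cohomology, and assume $k<0$. The cone of $z$ on $p_{1*}\cE$ is $\cE_{t_0}$, which lies in degrees $\ge0$. So $z$ is invertible on $H^k$. For $G\in\cA$ the $R$-module $\Hom(G,H^k)=\Hom(p_1^*G,\cE[k])$ is finitely generated, since $X$ is proper. By Nakayama's lemma it is annihilated by some $f\equiv1\bmod z$. If $G$ generates $H^k$, then $fH^k=0$. So after shrinking $T$ finitely often, $H^j=0$ for all $j<0$.

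Now the only possible negative cohomology of $\cE_t$ is the subobject of $H^0$ annihilated by the ideal of $t$. These subobjects form a direct sum in a noetherian object. So almost all of them vanish.
\end{proof}

Let $\sC\subset D^b(X)$ be the category of complexes supported on $C$. The following argument is modelled on \cite{flz}.

\begin{lemma}
The Harder-Narasimhan factors of an object $E\in\sC$ lie in $\sC$.
\end{lemma}
\begin{proof}
Let $\alpha:X\to\EE$ be one of the four projections, and let $Q\in\Pic^0(\EE)$ be very general. The bundle $\alpha^*Q$ is trivial near $C$, so $E\otimes\alpha^*Q\simeq E$. By Lemma~\ref{le:open} and uniqueness of the filtration, $E_j\otimes\alpha^*Q\simeq E_j$ for each factor $E_j$.

Let $\nu:T\to X$ be the normalization of a curve in the support of a cohomology sheaf $F$ of $E_j$. Then $\nu^*F$ modulo torsion is a bundle of rank $r>0$. Taking determinants shows that $\nu^*\alpha^*Q^r$ is trivial for very general $Q$. Hence $\alpha\circ\nu$ is constant. This holds for all four projections, so the curve is $C$.

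Thus all $E_j$ are supported on the union of $C$ and a finite set $\Sigma$ disjoint from $C$. The whole filtration splits accordingly. The part supported on $\Sigma$ is a Harder-Narasimhan filtration of the zero object, so it vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{th:none}}
By the last lemma $\sigma$ restricts to $\sC$. The group $K(\sC)$ is generated by $\cO_C(-1)$ and a point sheaf $\cO_p$. By \eqref{eq:zero} we may rescale $\sigma$ so that $Z(K(\sC))=\Z$. Then all phases in $\sC$ are integers.

Let $z$ be a general function vanishing at the double point, on a small affine neighborhood in $Y$. Let $\iota:H\to X$ be its zero locus in the preimage. The surface $H$ is the minimal resolution of an $A_1$-singularity. So $C^2=-2$ on $H$, and the category $\sD$ of bounded coherent complexes on $H$ supported on $C$ has Serre functor $[2]$.

For $G\in\sC$, the object $\iota_*\iota^*G$ is the cone of $z:G\to G$. Hence Proposition~\ref{pr:transfer} applies to the quasi-coherent categories with support in $C$, with $U=\iota_*$ and $\epsilon=0$. It gives a bounded t-structure on $\sD$ with heart $\iota_*^{-1}\cP(1)$. The function $-Z\circ\iota_*$ takes positive integer values on the non-zero objects of this heart, which therefore has finite length.

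The group $K(\sD)$ has the basis $\cO_p,\cO_C(-1)$. So the heart has exactly two simple objects $S_1,S_2$. By \eqref{eq:zero},
$$[\cO_C(-1)]=\pm(k_1[S_1]-k_2[S_2])\quad\text{with } k_1,k_2\ge1 .$$
Write $c_1(S_j)=b_jC$. Then $|k_1b_1-k_2b_2|=1$, which excludes $b_1b_2<0$. By Serre duality $\Hom(S_1,S_2[j])=0$ for $j\ne1$, and by Riemann-Roch
$$\dim\Hom(S_1,S_2[1])=-\chi(S_1,S_2)=-2b_1b_2\le0 .$$
So $S_1$ and $S_2$ are orthogonal in both directions, and $\sD$ is the direct sum of two non-zero subcategories. But $\sD$ is generated by the indecomposable objects $\cO_C$ and $\cO_p$, and $\Hom(\cO_C,\cO_p)\ne0$. This contradiction proves the theorem. \qed

\end{document}
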